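\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\lust}{lust}
\DeclareMathOperator*{\ave}{ave}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Unconditionality in Hardy spaces of Dirichlet series]
{Failure of unconditionality in Hardy spaces of Dirichlet series}
\author{Claude}
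\date{Autonomous unpublished manuscript}

\begin{abstract}
  The Hardy space $\HH^p$ is the completion of the Dirichlet polynomials under the norm
  \begin{equation*}
    \Bigl\|\sum_n a_nn^{-s}\Bigr\|_{\HH^p}
    = \lim_{R\to\infty}\Bigl(\frac1{2R}\int_{-R}^R\Bigl|\sum_n a_nn^{-it}\Bigr|^p\dif t\Bigr)^{1/p}.
  \end{equation*}
  We show that for $1\le p<\infty$, $p\ne2$, this space fails to have local unconditional
  structure. Consequently, it has no unconditional basis, which answers a question in the problem
  list of Saksman and Seip. It is also not isomorphic to $L^p$ or to any complemented subspace of a
  Banach lattice. The result is quantitative: the local unconditional constant of $H^p(\T^n)$ grows
  exponentially in~$n$, and the same holds for the Hardy and Bergman spaces of the unit ball
  of~$\C^n$ and for the Fock spaces on~$\C^n$.
\end{abstract}

\maketitle
\tableofcontents

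\section{Introduction}\label{sec:intro}

In 1913, H.~Bohr~\cite{Bohr} observed that a Dirichlet series becomes a power series in infinitely
many variables if each prime is regarded as a separate variable. This correspondence underlies the
theory of the spaces $\HH^p$, introduced by H.~Hedenmalm, P.~Lindqvist and K.~Seip~\cite{HLS} for
$p=2$ and by F.~Bayart~\cite{Bayart} for $1\le p<\infty$. It identifies $\HH^p$ with the Hardy space
$H^p(\T^\infty)$ of the infinite polydisc (see also~\cite{DGMS}). For $p\ne 2$, comparison with the
classical Hardy spaces suggests two questions:
\begin{itemize}
  \item Does $\HH^p$ have an unconditional basis?
  \item If $p>1$, is $\HH^p$ even isomorphic to $L^p$?
\end{itemize}
For $1<p<\infty$, the first one appears in the list of open problems of E.~Saksman and
K.~Seip~\cite{SS}.

Let us recall what is known. In finitely many variables, both answers are positive.
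R.~P.~Boas~\cite{Boas} showed that $H^p(\T)$ is isomorphic to $L^p$ for $1<p<\infty$, and
B.~Maurey~\cite{Maurey} proved that $H^1(\T)$ has an unconditional basis. Both facts pass to
$H^p(\T^n)$ by taking tensor products, with constants that are exponential in~$n$. In infinitely many
variables, S.~E.~Ebenstein~\cite{Ebenstein} proved that $H^p(\T^\infty)$ is not complemented in
$L^p(\T^\infty)$ if $p\neq2$. This concerns one particular embedding, so it decides neither question.
In the positive direction, A.~Aleman, J.-F.~Olsen and E.~Saksman~\cite{AOS} established a
Littlewood--Paley inequality in $\HH^p$, $1<p<\infty$. It provides an unconditional
finite-dimensional decomposition, and they used it to show that $(n^{-s})_{n=1}^\infty$ is a Schauder
basis. This basis is conditional unless $p=2$. To our knowledge, both questions have remained open.

The usual way to exclude \emph{all} unconditional bases goes back to Y.~Gordon and
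D.~R.~Lewis~\cite{GL}: one exhibits an absolutely summing operator that does not factor through an
$L^1$-space. G.~Pisier~\cite{Pisier} applied this method to translation invariant spaces. It cannot
succeed for $\HH^p$ with $p<2$, because every subspace of a Banach lattice of cotype~$2$ has the
Gordon--Lewis property. In that range, subspaces without unconditional bases have instead been
obtained by special constructions; see T.~Ketonen~\cite{Ketonen} and R.~Komorowski and
N.~Tomczak-Jaegermann~\cite{KT}.

In this paper, we answer both questions in the negative for all $1\le p<\infty$, $p\ne2$. We also
show that exponential growth of the constants in finitely many variables is unavoidable.

Our use of complemented copies is suggested by the work of R.~Lechner and T.~Speckhofer~\cite{LS} on Haar system Hardy
spaces. They compress an operator to a randomized faithful Haar system, that is, to a contractively
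complemented distributional copy of the space. The randomization is analyzed one level at a time,
with the other levels frozen. The outcome is that the diagonal of the operator stabilizes at a
scalar, which is known in advance as a limit of averages of diagonal entries. Their probabilistic
lemma builds on~\cite{LMMS}; for a recent use of reduction to scalars, see~\cite{AA}.

We study the rank-one operators into which an unconditional basis splits the
identity. No theorem of~\cite{LS} is needed, and the estimates are different. First, we locate in
$\HH^p$ contractively complemented copies of certain spaces of multilinear forms, in which every level
can be rotated without changing distributions. Averaging over these rotations turns each rank-one
operator into a scalar, its normalized trace, and we know in advance that these scalars add up
to~$1$. Next, we examine a single level by means of two random tests. A test with stable random
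variables forces a rank-one operator to act like a point evaluation on that level. A second test,
which exploits analyticity, rules out point evaluations. Thus the rank-one operators cannot
stabilize: every level costs a fixed factor, and these factors multiply.

The property that we actually disprove is the following one, which was introduced in~\cite{GL}.

\begin{dfn}\label{dfn:lust}
  For a Banach space $E$, let $\lust(E)$ be the infimum of all $L$ with the following property: for
  every finite-dimensional subspace $F\subset E$, there are a finite-dimensional space $U$ with a
  $1$-unconditional basis and operators $A\colon F\to U$, $B\colon U\to E$ such that $BAx=x$ for all
  $x\in F$ and $\|A\|\|B\|\le L$. We say that $E$ has \emph{local unconditional structure} if
  $\lust(E)<\infty$.
\end{dfn}

Spaces with an unconditional basis have local unconditional structure, and so does every space that
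is isomorphic to a complemented subspace of a Banach lattice (see~\cite{FJT} or
\cite[Chapter~17]{DJT}). After fixing notation, we state our results in Section~\ref{sec:main}.

\section{Notation and basic definitions}\label{sec:notation}

All Banach spaces are complex, and $1$-unconditionality refers to complex multipliers of modulus one.
Inner products are linear in the first variable, Hilbert space norms are written as $|\cdot|$, and
$p'$ is the exponent conjugate to~$p$. Compact groups carry their normalized Haar measure. For
$n\in\N\cup\{\infty\}$, the space $H^p(\T^n)$ is the closure of the analytic polynomials in
$L^p(\T^n)$. The only fact about Dirichlet series that we use is that $\HH^p$ is isometric to
$H^p(\T^\infty)$; see~\cite{Bayart}.

\subsection{Spaces of multilinear forms}

Let $\mathbb{S}$ be the unit sphere of $\C^2$ with its uniform probability measure, and put
\begin{equation*}
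  H=\C^2\otimes\C^2,\qquad
  \Omega=\{\omega'\otimes\omega'':\omega',\omega''\in\mathbb{S}\},\qquad
  G=\{g'\otimes g'':g',g''\in U(2)\}.
\end{equation*}
We denote by $\sigma$ the law of $\omega'\otimes\omega''$ for independent, uniformly distributed
$\omega',\omega''$. Its support is~$\Omega$, and for every $a\in\Omega$, it is the image of the Haar
measure of $G$ under $g\mapsto g^{-1}a$.

Let $H_l=H^{\otimes l}$ and $H_0=\C$. We call the $l$ factors of $H_l$ its \emph{levels}, and we
identify $\omega=(\omega_1,\dots,\omega_l)\in\Omega^l$ with
$\omega_1\otimes\dots\otimes\omega_l\in H_l$. By checking it on elementary tensors, one obtains the
formula
\begin{equation}\label{eq:reproducing}
  \ip{x}{y}=4^l\int_{\Omega^l}\ip{x}{\omega}\ip{\omega}{y}\dif\sigma^l(\omega),\qquad x,y\in H_l.
\end{equation}

\begin{dfn}
  For $1\le r\le\infty$ and $x\in H_l$, let $\|x\|_r$ be the norm of the function
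  $\omega\mapsto\ip{x}{\omega}$ in $L^r(\sigma^l)$. We put $X_l^p=(H_l,\|\cdot\|_p)$. When $p$ is
  fixed, the dual norm is denoted by
  \begin{equation*}
    \|y\|_*=\sup\{|\ip{x}{y}|:\|x\|_p\le1\},\qquad y\in H_l.
  \end{equation*}
\end{dfn}

The group $G^l$ acts on $H_l$ level by level. This action preserves the distribution of
$\ip{x}{\cdot}$, and hence all of the norms above. The squared modulus of a coordinate of a random
point of $\mathbb S$ is uniformly distributed on $[0,1]$. Therefore, for $r<\infty$,
\begin{equation}\label{eq:cr}
  \|a\|_r=c_r^l,\quad a\in\Omega^l,\qquad\text{where}\qquad c_r=(1+r/2)^{-2/r}.
\end{equation}
Note that $c_2=1/2$ and that $\|x\|_2=2^{-l}|x|$ for all $x\in H_l$.

\subsection{Additional definitions}

\begin{dfn}
  A finite family $(\phi_s,\psi_s)_s$ in $H_l\times H_l$ is an \emph{$L$-resolution} of $X_l^p$ if for
  all $x,y\in H_l$,
  \begin{equation}\label{eq:resolution}
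    x=\sum_s\ip{x}{\phi_s}\psi_s
    \qquad\text{and}\qquad
    \sum_s|\ip{x}{\phi_s}|\,|\ip{y}{\psi_s}|\le L\|x\|_p\|y\|_*.
  \end{equation}
\end{dfn}

\begin{rem}\label{rem:resolution}
  If $L>\lust(X_l^p)$, then $X_l^p$ has an $L$-resolution. Indeed, take $U,A,B$ as in
  Definition~\ref{dfn:lust} for $F=E=X_l^p$, and let $(e_s)_s$ be the $1$-unconditional basis of~$U$.
  Write $Ax=\sum_s\ip{x}{\phi_s}e_s$ and put $\psi_s=Be_s$. Then
  $\|\sum_s t_s\ip{x}{\phi_s}\psi_s\|_p\le L\|x\|_p$ for all $t_s\in\T$, which
  gives~\eqref{eq:resolution}.
\end{rem}

\begin{rem}\label{rem:factor}
  It is immediate from Definition~\ref{dfn:lust} that if $A\colon E\to F$ and $B\colon F\to E$ satisfy
  $BA=I_E$, then $\lust(E)\le\|A\|\|B\|\lust(F)$.
\end{rem}

\begin{dfn}
  A \emph{radial measure} on $\C^n$ is a unitarily invariant probability measure $m\neq\delta_0$ with
  finite moments of all orders. We denote by $P^p(m)$ the closure of the analytic polynomials in
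  $L^p(m)$.
\end{dfn}

The Hardy space and the Bergman space of the unit ball, as well as the Fock spaces, are of this form.

\section{Main results}\label{sec:main}

Throughout this section, $1\le p<\infty$ and $p\neq2$.

\begin{thm}\label{thm:A}
  The space $\HH^p$ does not have local unconditional structure. In particular:
  \begin{enumerate}[(i)]
    \item $\HH^p$ has no unconditional basis.
    \item $\HH^p$ is not isomorphic to $L^p$, nor to any complemented subspace of a Banach lattice.
  \end{enumerate}
\end{thm}

This follows from a quantitative statement in finitely many variables.

\begin{thm}\label{thm:B}
  There are $c>0$ and $b>1$, depending only on $p$, such that $\lust(E)\ge c\,b^n$ whenever $n\in\N$
  and $E$ is one of the following spaces:
  \begin{enumerate}[(i)]
    \item $E=H^p(\T^n)$;
    \item $E=P^p(m)$ for a radial measure $m$ on $\C^n$.
  \end{enumerate}
\end{thm}

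Both theorems are proved in Section~\ref{sec:proofs}.

\begin{rem}
  For $1<p<\infty$, the Riesz projection on $L^p(\T)$ has norm $1/\sin(\pi/p)$; see~\cite{HV}. Hence
  $\lust(H^p(\T^n))\le\sin(\pi/p)^{-n}$, and the growth is indeed exponential. Our value of $b$ comes
  from a compactness argument, and we do not determine the optimal one.
\end{rem}

\begin{rem}
  Theorem~\ref{thm:A} remains true if $\HH^p$ is regarded as a real Banach space. This is because local
  unconditional structure passes to the complexification, which contains a complemented copy of the
  complex space~$\HH^p$.
\end{rem}

The core of the paper is the following finite-dimensional result, whose proof is completed in
Section~\ref{sec:instability}.

\begin{thm}\label{thm:C}
  There are $c_0>0$ and $b_0>1$, depending only on $p$, such that $\lust(X_l^p)\ge c_0b_0^l$ for all
  $l\in\N$.
\end{thm}

\section{Properties of the spaces of multilinear forms}\label{sec:properties}

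We first show that the product vectors are extremal on a single level. This is an elementary relative
of the Wehrl-type inequalities for coherent states (cf.~\cite{Lieb}).

\begin{lem}\label{lem:extremal}
  Let $\phi\in H\setminus\Omega$ with $|\phi|=1$. Then $\|\phi\|_r>c_r$ for $1\le r<2$, and
  $\|\phi\|_r<c_r$ for $2<r<\infty$.
\end{lem}

\begin{proof}
  By the singular value decomposition and $G$-invariance, we may assume that
  $\phi=\sqrt\alpha\,e_1\otimes e_1+\sqrt{1-\alpha}\,e_2\otimes e_2$ with $0<\alpha<1$. Integrating first
  in $\omega''$ and then in $\omega'$ gives
  \begin{equation*}
    \|\phi\|_r^r=\frac1{1+r/2}\int_0^1\bigl(\alpha t+(1-\alpha)(1-t)\bigr)^{r/2}\dif t.
  \end{equation*}
  As a function of $\alpha\in[0,1]$, the right-hand side is strictly concave if $r<2$ and strictly
  convex if $r>2$. It equals $c_r^r$ at both endpoints.
\end{proof}

Given $a=a'\otimes a''\in\Omega$ and $z\in\C$, let $d'_z$ be the operator on $\C^2$ that fixes $a'$ and
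multiplies the orthogonal complement of $a'$ by~$z$. Define $d''_z$ in the same way for $a''$, and put
$d_z^a=d'_z\otimes d''_z$. Then $d_z^a$ is a polynomial in $z$, and
\begin{equation}\label{eq:dz}
  d_z^a\in G\quad\text{for }z\in\T,\qquad d_0^ax=\ip{x}{a}a\quad\text{for }x\in H.
\end{equation}

\begin{lem}\label{lem:basic}
  Let $1\le p,r<\infty$ and $l\in\N$.
  \begin{enumerate}[(i)]
    \item For $x_j,y_j\in H$, we have $\|x_1\otimes\dots\otimes x_l\|_p=\prod_j\|x_j\|_p$ and
          $\|y_1\otimes\dots\otimes y_l\|_*\le\prod_j\|y_j\|_*$.
    \item For $x\in H_l$ and $a\in\Omega^l$, we have $c_r^l|\ip{x}{a}|\le\|x\|_r$. In particular,
          $\|a\|_p\|a\|_*\le1$.
    \item For $y\in H_l$, we have $\|y\|_*\le4^l\|y\|_{p'}$.
  \end{enumerate}
\end{lem}

\begin{proof}
  (i) The identity follows from Fubini's theorem. By the Hahn--Banach theorem, there are
  $f_j\in L^{p'}(\sigma)$ of norm $\|y_j\|_*$ such that
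  $\ip{x}{y_j}=\int\ip{x}{\omega}f_j(\omega)\dif\sigma(\omega)$ for all $x\in H$. The function
  $f_1\otimes\dots\otimes f_l$ represents $y_1\otimes\dots\otimes y_l$ in the same way, which proves the
  inequality.

  (ii) By~\eqref{eq:dz}, the vector $\ip{x}{a}a$ is the average over $z\in\T$ of the vectors
  $(d_z^{a_1}\otimes\dots\otimes d_z^{a_l})x$. Each of them has the same norm $\|\cdot\|_r$ as~$x$. Now
  use~\eqref{eq:cr}.

  (iii) Apply H\"older's inequality to~\eqref{eq:reproducing}.
\end{proof}

For $x,y\in H$, we define
\begin{equation*}
  \Lambda(x,y)=4\int_\Omega|\ip{x}{\omega}|\,|\ip{y}{\omega}|\dif\sigma(\omega).
\end{equation*}
The next lemma says that the decomposition~\eqref{eq:reproducing} of the identity into point
evaluations is not $1$-unconditional on $X_1^p$.

\begin{lem}\label{lem:pair}
  Let $1\le p<\infty$, $p\ne2$. Then there are $x_0,y_0\in H$ with $\|x_0\|_p\|y_0\|_*=1$ and
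  $\Lambda(x_0,y_0)>1$.
\end{lem}

\begin{proof}
  Call $y$ norming for $x\neq0$ if $\|y\|_*=1$ and $\ip{x}{y}=\|x\|_p$. Suppose that for every $x\ne0$,
  all norming vectors are multiples of~$x$. Then $\|x\|_p|x|^{-2}x$ is the only subgradient of the
  convex function $\|\cdot\|_p$ at~$x$. So this function is differentiable on $H\setminus\{0\}$ with a
  radial gradient, and it is therefore constant on the Euclidean unit sphere. This contradicts
  Lemma~\ref{lem:extremal}. Hence there are linearly independent $x_0,y_0$ with
  $\ip{x_0}{y_0}=\|x_0\|_p=\|y_0\|_*=1$.

  By~\eqref{eq:reproducing}, we have $\Lambda(x_0,y_0)\ge1$. Assume that equality holds. By continuity
  and homogeneity, we then get
  \begin{equation*}
    \ip{x_0}{z'\otimes z''}\,\overline{\ip{y_0}{z'\otimes z''}}\ge0,\qquad z',z''\in\C^2.
  \end{equation*}
  Thus the antiholomorphic function $\ip{x_0}{z'\otimes z''}/\ip{y_0}{z'\otimes z''}$ is real-valued on
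  a ball in $\C^4$ where its denominator does not vanish. It is therefore equal to a constant $t$ on
  that ball. It follows that the polynomial $\ip{x_0-ty_0}{z'\otimes z''}$ vanishes identically, so
  $x_0=ty_0$, which is a contradiction.
\end{proof}

By analyticity, the gain in Lemma~\ref{lem:pair} is inherited by any pair of vectors that is close to
a point evaluation.

\begin{lem}\label{lem:submean}
  For all $x,y,\phi,\psi\in H$ and $a\in\Omega$, we have
  \begin{equation*}
    4\int_G|\ip{gx}{\phi}|\,|\ip{gy}{\psi}|\dif g\ge\Lambda(x,y)\,|\ip{a}{\phi}|\,|\ip{a}{\psi}|.
  \end{equation*}
\end{lem}

\begin{proof}
  For $g\in G$, the function $F_g(z)=\ip{d_z^agx}{\phi}\ip{d_z^agy}{\psi}$ is an analytic polynomial.
  By~\eqref{eq:dz} and the invariance of the Haar measure, the left-hand side equals
  \begin{equation*}
    4\int_G\int_\T|F_g(z)|\dif z\dif g
    \ge4\int_G|F_g(0)|\dif g
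    =4|\ip{a}{\phi}|\,|\ip{a}{\psi}|\int_G|\ip{x}{g^{-1}a}|\,|\ip{y}{g^{-1}a}|\dif g.
  \end{equation*}
  It remains to recall that $g^{-1}a$ has law $\sigma$.
\end{proof}

\section{Embeddings and projections}\label{sec:embeddings}

We now place the spaces $X_l^p$ inside spaces of analytic functions. These copies play the role that
faithful Haar systems and their projections have in~\cite{LS}. Each level is built from blocks of
new variables, and the projection is an average of isometries.

\begin{pro}\label{pro:torus}
  Let $1\le p<\infty$ and $\eta>0$. There is $N\in\N$ such that for all $l\in\N$ and
  $4Nl\le n\le\infty$, there are operators $A\colon X_l^p\to H^p(\T^n)$ and
  $B\colon H^p(\T^n)\to X_l^p$ with $BA=I$ and $\|A\|\|B\|\le(1+\eta)^{2l}$.
\end{pro}

\begin{proof}
  Define $J_N\colon\C^2\to H^p(\T^{2N})$ by
  \begin{equation*}
    J_N(t_1,t_2)=\frac{t_1}{\sqrt N}\sum_{i=1}^Nz_i+\frac{t_2}{\sqrt N}\sum_{i=N+1}^{2N}z_i.
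  \end{equation*}
  By Khintchine's inequality, all moments of $J_Nt$ are bounded uniformly in $N$ and $t\in\mathbb S$.
  The central limit theorem therefore shows that, for $t\in\mathbb S$, the norm $\|J_Nt\|_{L^p}$
  converges to the $L^p$-norm of a standard complex Gaussian variable. By equicontinuity, the
  convergence is uniform on~$\mathbb S$. The norm $\|\ip{t}{\cdot}\|_{L^p(\mathbb S)}$ is constant on
  $\mathbb S$ as well. So for large $N$, a multiple $J$ of $J_N$ satisfies
  \begin{equation}\label{eq:J}
    \|\ip{t}{\cdot}\|_{L^p(\mathbb S)}\le\|Jt\|_{L^p}\le(1+\eta)\|\ip{t}{\cdot}\|_{L^p(\mathbb S)},
    \qquad t\in\C^2.
  \end{equation}

  Split the first $4Nl$ variables into $2l$ groups of size $2N$, and let $A=J^{\otimes2l}$ on
  $H_l=(\C^2)^{\otimes2l}$. We apply~\eqref{eq:J} in one tensor factor at a time, keeping the variables
  of the other factors fixed. By Fubini's theorem, this gives
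  \begin{equation*}
    \|x\|_p\le\|Ax\|_{L^p}\le(1+\eta)^{2l}\|x\|_p,\qquad x\in H_l.
  \end{equation*}

  Next, for $f\in H^p(\T^{2N})$, put
  \begin{equation*}
    Qf(z)=\ave_{\pi}\int_\T\bar t\,f(tz_{\pi(1)},\dots,tz_{\pi(2N)})\dif t,
  \end{equation*}
  where $\pi$ runs through the permutations of $\{1,\dots,2N\}$ that leave $\{1,\dots,N\}$ invariant.
  Since $f$ is analytic, the integral extracts its linear part. Hence $Q$ is a projection onto
  $J(\C^2)$. Applying $Q$ in each of the $2l$ groups and integrating out the remaining variables, we
  obtain a contractive projection $\widetilde Q$ from $H^p(\T^n)$ onto $A(H_l)$. We take
  $B=A^{-1}\widetilde Q$.
\end{proof}

\begin{pro}\label{pro:radial}
  Let $1\le p<\infty$, let $n\ge4l$, and let $m$ be a radial measure on $\C^n$. Then $X_l^p$ is isometric
  to a $1$-complemented subspace of $P^p(m)$.
\end{pro}

\begin{proof}
  Write $z=(z^1,\dots,z^{2l},z^0)$ with $z^1,\dots,z^{2l}\in\C^2$ and $z^0\in\C^{n-4l}$. For $x\in H_l$,
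  consider the analytic polynomial
  $F_x(z)=\ip{x}{\overline{z^1}\otimes\dots\otimes\overline{z^{2l}}}$. Averaging over $U(2)^{2l}$ yields
  \begin{equation*}
    \int|F_x|^p\dif m=\|x\|_p^p\int\prod_{j=1}^{2l}|z^j|^p\dif m(z),
  \end{equation*}
  and the last integral is finite and positive. The operator that sends $f$ to
  \begin{equation*}
    z\mapsto\int_{\T^{2l+1}}\bar t_1\cdots\bar t_{2l}\,f(t_1z^1,\dots,t_{2l}z^{2l},t_0z^0)\dif t
  \end{equation*}
  is a contractive projection from $P^p(m)$ onto $\{F_x:x\in H_l\}$.
\end{proof}

\section{Randomization of resolutions}\label{sec:randomization}

In this section, we insert random vectors into~\eqref{eq:resolution}. Let $1<q<2$, and let $\nu$ be a
compactly supported probability measure on $H\times H$. For $\phi,\psi\in H_l$, we define
\begin{align*}
  D_l(\phi,\psi)&=4^l\int_{\Omega^l}|\ip{\omega}{\phi}|\,|\ip{\omega}{\psi}|\dif\sigma^l(\omega),\\
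  T_l^\nu(\phi,\psi)&=4^l\int|\ip{x_1\otimes\dots\otimes x_l}{\phi}|\,
                      |\ip{y_1\otimes\dots\otimes y_l}{\psi}|\prod_{j=1}^l\dif\nu(x_j,y_j),\\
  N_l^q(\phi,\psi)&=c_q^{-l}\|\phi\|_q\,|\psi|.
\end{align*}
For $l=0$, all three quantities are understood to be $|\phi\psi|$. The first one dominates the trace
of the operator $\ip{\cdot}{\phi}\psi$, while the other two are controlled by unconditionality.

\begin{pro}\label{pro:tests}
  Let $1\le p<\infty$ and $l\in\N$, and let $(\phi_s,\psi_s)_s$ be an $L$-resolution of $X_l^p$. Then
  the following estimates hold, with a constant $C\ge1$ that depends only on $p$ and $q$.
  \begin{enumerate}[(i)]
    \item $\sum_sD_l(\phi_s,\psi_s)\ge4^l$.
    \item If $\|x\|_p\|y\|_*\le1$ for $\nu$-almost all $(x,y)$, then
          $\sum_sT_l^\nu(\phi_s,\psi_s)\le4^lL$.
    \item If $p<q<2$, then $\sum_sN_l^q(\phi_s,\psi_s)\le Cl\,4^lL$.
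    \item If $p'<q<2$, then $\sum_sN_l^q(\psi_s,\phi_s)\le Cl\,4^lL$.
  \end{enumerate}
\end{pro}

\begin{proof}
  Taking the trace in~\eqref{eq:resolution} gives $\sum_s\ip{\psi_s}{\phi_s}=4^l$. Together
  with~\eqref{eq:reproducing}, this proves~(i). Assertion~(ii) follows by
  integrating~\eqref{eq:resolution} and using Lemma~\ref{lem:basic}~(i).

  For the remaining assertions, we use two independent random vectors in $H_l$. The first is a
  symmetric $q$-stable vector $\xi$ with spectral measure $\sigma^l$ (see \cite[Chapter~2]{ST}), that
  is,
  \begin{equation*}
    \E\exp(i\re\ip{\xi}{\phi})=\exp\Bigl(-\int|\re\ip{\omega}{\phi}|^q\dif\sigma^l(\omega)\Bigr),
    \qquad\phi\in H_l.
  \end{equation*}
  Since $\sigma^l$ is invariant under multiplication by unimodular scalars, the right-hand side equals
  $\exp(-\beta\|\phi\|_q^q)$, where $\beta=\int_\T|\re t|^q\dif t$. So $\ip{\xi}{\phi}$ has the same law
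  as $\|\phi\|_q\,\xi_0$, where $\xi_0$ is a complex $q$-stable variable whose law depends only on~$q$.
  For $1\le r<q$, we have $0<\E|\xi_0|^r<\infty$, and Fubini's theorem and~\eqref{eq:cr} yield
  \begin{equation}\label{eq:stable}
    \E|\ip{\xi}{\phi}|=\|\phi\|_q\,\E|\xi_0|
    \qquad\text{and}\qquad
    \E\|\xi\|_r\le(\E\|\xi\|_r^r)^{1/r}=c_q^l(\E|\xi_0|^r)^{1/r}.
  \end{equation}

  The second is a standard complex Gaussian vector $\gamma$ in $H_l$. For $k\in\N$, we have
  $\E\|\gamma\|_{2k}^{2k}=k!$, and hence $\E\|\gamma\|_{2k}\le\sqrt k$. We take $k=l^2$ and note that
  $c_{2k}^{-l}=(1+l^2)^{1/l}\le3$. By Lemma~\ref{lem:basic}~(ii), we obtain
  \begin{equation}\label{eq:gauss}
    \E|\ip{\gamma}{\psi}|=\frac{\sqrt\pi}{2}|\psi|
    \qquad\text{and}\qquad
    \E\|\gamma\|_\infty\le3l.
  \end{equation}

  If $p<q<2$, we put $x=\xi$ and $y=\gamma$ in~\eqref{eq:resolution} and take expectations. By
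  independence and Lemma~\ref{lem:basic}~(iii),
  \begin{equation*}
    \frac{\sqrt\pi}2\,\E|\xi_0|\sum_s\|\phi_s\|_q|\psi_s|
    \le4^lL\,\E\|\xi\|_p\,\E\|\gamma\|_\infty
    \le3l\,4^lL\,c_q^l(\E|\xi_0|^p)^{1/p}.
  \end{equation*}
  This is~(iii). For~(iv), we put $x=\gamma$ and $y=\xi$ instead. Then
  $\|\gamma\|_p\|\xi\|_*\le4^l\|\gamma\|_\infty\|\xi\|_{p'}$, and we conclude by~\eqref{eq:gauss}
  and~\eqref{eq:stable} with $r=p'$.
\end{proof}

\section{Instability of rank-one operators}\label{sec:instability}

We will show that the estimates in Proposition~\ref{pro:tests} are incompatible unless $L$ is
exponentially large. Freezing all levels but one turns a rank-one operator into a random family of
rank-one operators on~$H$. For this reason, the estimate for a single level has to cover mixtures.

\begin{dfn}\label{dfn:triple}
  Let $S$ be the Euclidean unit sphere of $H$, and let $1<q<2$. We call $(u,v,w)$ a \emph{$q$-triple}
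  if there are finite positive measures $\lambda$ on $S\times S$ and $\mu_1,\mu_2$ on $S$ such that for
  all $x,y\in H$,
  \begin{gather*}
    u(x,y)=\int|\ip{x}{\phi}|\,|\ip{y}{\psi}|\dif\lambda(\phi,\psi),\\
    v(x)=\Bigl(\int|\ip{x}{\phi}|^q\dif\mu_1(\phi)\Bigr)^{1/q},\qquad
    w(x)=\Bigl(\int|\ip{x}{\psi}|^2\dif\mu_2(\psi)\Bigr)^{1/2}.
  \end{gather*}
\end{dfn}

By homogeneity, we get the same triples if we allow finite measures with bounded support in
$H\times H$ and $H$. Below, $\|v\|_r$ and $\|w\|_r$ denote the norms in $L^r(\sigma)$. We will use the
following observation twice.

\begin{rem}\label{rem:compact}
  Let $f_0,f_1$ be continuous real functions on a compact space. Suppose that $f_0\ge0$ and that
  $f_1>0$ on $\{f_0=0\}$. Then $(1-\varepsilon)f_0+\varepsilon f_1>0$ everywhere for all sufficiently
  small $\varepsilon>0$. This is clear on $\{f_1>0\}$, while on the compact set $\{f_1\le0\}$, the
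  function $f_0$ is bounded away from zero.
\end{rem}

\begin{lem}\label{lem:one-level}
  Let $1<q<2$, and let $x_0,y_0\in H$ satisfy $\Lambda(x_0,y_0)>1$. Let $\nu_0$ be the law of
  $(\omega,\omega)$ under $\sigma$, and let $\nu_1$ be the law of $(gx_0,gy_0)$ under the Haar measure
  of~$G$. Then there are $\varepsilon,\theta,\rho\in(0,1)$ such that, with
  $\nu=(1-\varepsilon)\nu_0+\varepsilon\nu_1$, every $q$-triple $(u,v,w)$ satisfies
  \begin{equation}\label{eq:one-level}
    4\int_\Omega u(\omega,\omega)^\theta\bigl(v(\omega)w(\omega)\bigr)^{1-\theta}\dif\sigma(\omega)
    \le\rho\Bigl(4\int u\dif\nu\Bigr)^\theta\Bigl(\frac2{c_q}\|v\|_q\|w\|_2\Bigr)^{1-\theta}.
  \end{equation}
\end{lem}

\begin{proof}
  Both sides have the same homogeneity in each of $u$, $v$ and $w$, so we may assume that
  $\lambda,\mu_1,\mu_2$ are probability measures. These form a weak* compact set. By equicontinuity,
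  $u$, $v$ and $w$ depend continuously on them, with respect to uniform convergence on bounded sets.
  Moreover, $\int u\dif\nu_0>0$, because for $\phi,\psi\in S$, the function
  $\ip{\omega}{\phi}\ip{\omega}{\psi}$ is nonzero for $\sigma$-almost all~$\omega$.

  \medskip\noindent\textit{Step 1: The case $\theta=0$.}
  We have $\|w\|_2=1/2$. By Lemma~\ref{lem:extremal} and the triangle inequality in $L^{2/q}(\sigma)$,
  \begin{equation*}
    \|v\|_q^q=\int\|\phi\|_q^q\dif\mu_1(\phi)\ge c_q^q
    \qquad\text{and}\qquad
    \|v\|_2^q=\|v^q\|_{2/q}\le\int\|\phi\|_2^q\dif\mu_1(\phi)=2^{-q}.
  \end{equation*}
  Therefore,
  \begin{equation}\label{eq:step1}
    4\int_\Omega vw\dif\sigma\le4\|v\|_2\|w\|_2\le1\le\frac2{c_q}\|v\|_q\|w\|_2.
  \end{equation}
  Suppose that equality holds throughout~\eqref{eq:step1}. Then $\mu_1$ is concentrated on $\Omega$, by
  Lemma~\ref{lem:extremal}. Since $L^{2/q}(\sigma)$ is strictly convex, the functions
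  $|\ip{\cdot}{\phi}|^q$ coincide for $\mu_1$-almost all~$\phi$. Equality in the Cauchy--Schwarz
  inequality gives $w=v$ on~$\Omega$. Thus, there is $a\in\Omega$ such that
  \begin{equation}\label{eq:equality}
    v(\omega)=w(\omega)=|\ip{\omega}{a}|,\qquad\omega\in\Omega.
  \end{equation}

  \medskip\noindent\textit{Step 2: The choice of $\varepsilon$.}
  On the compact set of all pairs $(\lambda,a)$ with $a\in\Omega$, consider the continuous functions
  \begin{equation*}
    M=4\int_\Omega u(\omega,\omega)^{1/2}|\ip{\omega}{a}|\dif\sigma(\omega)
    \qquad\text{and}\qquad
    f_i=4\int u\dif\nu_i-M^2,\quad i=0,1.
  \end{equation*}
  Since $4\int|\ip{\omega}{a}|^2\dif\sigma(\omega)=1$, the Cauchy--Schwarz inequality gives $f_0\ge0$. If
  $f_0=0$, then
  \begin{equation*}
    u(\omega,\omega)=M^2|\ip{\omega}{a}|^2
  \end{equation*}
  holds almost everywhere, and by continuity for all $\omega\in\Omega$. In particular,
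  $u(a,a)=M^2>0$. Integrating the inequality of Lemma~\ref{lem:submean} with respect to $\lambda$, we
  obtain
  \begin{equation*}
    4\int u\dif\nu_1\ge\Lambda(x_0,y_0)\,u(a,a)>M^2,
  \end{equation*}
  so $f_1>0$ at such a pair. By Remark~\ref{rem:compact}, we can fix $\varepsilon\in(0,1)$ such that for
  all $(\lambda,a)$,
  \begin{equation}\label{eq:step2}
    M^2<4\int u\dif\nu.
  \end{equation}

  \medskip\noindent\textit{Step 3: The choice of $\theta$ and $\rho$.}
  For $0\le\theta\le1/2$, let $R_\theta$ be the left-hand side of~\eqref{eq:one-level} divided by the
  right-hand side without the factor~$\rho$. This is a continuous function of
  $(\lambda,\mu_1,\mu_2)$. By Step~1, we have $R_0\le1$, and~\eqref{eq:equality} holds wherever $R_0=1$.
  At such a point,
  \begin{equation*}
    R_{1/2}=M\Bigl(4\int u\dif\nu\Bigr)^{-1/2}<1
  \end{equation*}
  by~\eqref{eq:step2}. On the other hand, H\"older's inequality yields
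  \begin{equation*}
    R_\theta\le R_0^{1-2\theta}R_{1/2}^{2\theta}\le(1-2\theta)R_0+2\theta R_{1/2}.
  \end{equation*}
  Applying Remark~\ref{rem:compact} to $1-R_0$ and $1-R_{1/2}$, we find $\theta\in(0,1/2)$ such that
  $R_\theta<1$ everywhere. We put $\rho=\max R_\theta$, which is less than~$1$ by compactness.
\end{proof}

We now iterate this estimate. The induction follows the pattern used to tensorize hypercontractive
inequalities (see, e.g.,~\cite{Beckner}).

\begin{pro}\label{pro:instability}
  Let $q,\nu,\theta,\rho$ be as in Lemma~\ref{lem:one-level}. Then for all $l\ge0$ and
  $\phi,\psi\in H_l$,
  \begin{equation*}
    D_l(\phi,\psi)\le\rho^l\,T_l^\nu(\phi,\psi)^\theta N_l^q(\phi,\psi)^{1-\theta}.
  \end{equation*}
\end{pro}

\begin{proof}
  The case $l=0$ is trivial. Let $l\ge1$, and assume that the inequality holds for $l-1$. For $x\in H$
  and $\zeta\in H_{l-1}$, define $\phi_x\in H_{l-1}$ and $\phi^\zeta\in H$ by
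  \begin{equation*}
    \ip{\zeta}{\phi_x}=\ip{x\otimes\zeta}{\phi}=\ip{x}{\phi^\zeta},
  \end{equation*}
  and use the same notation for $\psi$. Put
  \begin{equation*}
    u(x,y)=T_{l-1}^\nu(\phi_x,\psi_y),\qquad v(x)=c_q^{-(l-1)}\|\phi_x\|_q,\qquad w(x)=|\psi_x|.
  \end{equation*}
  Written out, $u(x,y)$ is an integral of $|\ip{x}{\phi^\zeta}|\,|\ip{y}{\psi^{\zeta'}}|$ with respect to a
  finite, compactly supported measure in $(\zeta,\zeta')$. Likewise, $v(x)^q$ and $w(x)^2$ are integrals
  of $|\ip{x}{\phi^\zeta}|^q$ and $|\ip{x}{\psi^\zeta}|^2$. So $(u,v,w)$ is a $q$-triple. By Fubini's
  theorem,
  \begin{equation*}
    4\int u\dif\nu=T_l^\nu(\phi,\psi),\qquad
    c_q^{-1}\|v\|_q=c_q^{-l}\|\phi\|_q,\qquad
    2\|w\|_2=|\psi|.
  \end{equation*}
  The induction hypothesis, followed by Lemma~\ref{lem:one-level}, gives
  \begin{align*}
    D_l(\phi,\psi)
    &=4\int_\Omega D_{l-1}(\phi_\omega,\psi_\omega)\dif\sigma(\omega)\\
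    &\le\rho^{l-1}\cdot4\int_\Omega u(\omega,\omega)^\theta
      \bigl(v(\omega)w(\omega)\bigr)^{1-\theta}\dif\sigma(\omega)\\
    &\le\rho^l\,T_l^\nu(\phi,\psi)^\theta N_l^q(\phi,\psi)^{1-\theta}.\qedhere
  \end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
  Fix $q$ with $\min(p,p')<q<2$, and take $x_0,y_0$ from Lemma~\ref{lem:pair}. Let $l\in\N$ and
  $L>\lust(X_l^p)$. By Remark~\ref{rem:resolution}, there is an $L$-resolution $(\phi_s,\psi_s)_s$
  of~$X_l^p$.

  \medskip\noindent\textit{Case 1: $p<2$.}
  Let $\nu,\theta,\rho$ be given by Lemma~\ref{lem:one-level}; they do not depend on~$l$. We have
  $\|x\|_p\|y\|_*\le1$ for $\nu$-almost all $(x,y)$. For $\nu_0$, this follows from
  Lemma~\ref{lem:basic}~(ii), and for $\nu_1$, it follows from the $G$-invariance of the norms. We
  combine Proposition~\ref{pro:instability} with H\"older's inequality and
  Proposition~\ref{pro:tests}~(i)--(iii):
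  \begin{align*}
    4^l\le\sum_sD_l(\phi_s,\psi_s)
    &\le\rho^l\Bigl(\sum_sT_l^\nu(\phi_s,\psi_s)\Bigr)^\theta
      \Bigl(\sum_sN_l^q(\phi_s,\psi_s)\Bigr)^{1-\theta}\\
    &\le\rho^l\,Cl\,4^lL.
  \end{align*}

  \medskip\noindent\textit{Case 2: $p>2$.}
  Since $\Lambda$ is symmetric, we may apply Lemma~\ref{lem:one-level} to the pair $(y_0,x_0)$. This
  yields a measure $\tilde\nu$ and numbers $\theta,\rho$. Let $\nu$ be the image of $\tilde\nu$ under
  $(y,x)\mapsto(x,y)$. Again, $\|x\|_p\|y\|_*\le1$ for $\nu$-almost all $(x,y)$. Moreover,
  \begin{equation*}
    D_l(\psi,\phi)=D_l(\phi,\psi)\qquad\text{and}\qquad
    T_l^{\tilde\nu}(\psi,\phi)=T_l^\nu(\phi,\psi).
  \end{equation*}
  We apply Proposition~\ref{pro:instability}, with $\tilde\nu$, to the pairs $(\psi_s,\phi_s)$, and we
  use part~(iv) of Proposition~\ref{pro:tests} in place of part~(iii). This gives
  $4^l\le\rho^l\,Cl\,4^lL$ as before.

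  \medskip
  In both cases, $\lust(X_l^p)\ge\rho^{-l}/(Cl)$. The theorem follows with any $b_0\in(1,1/\rho)$ and a
  suitable $c_0>0$.
\end{proof}

\section{Proofs of Theorem~\ref{thm:A} and Theorem~\ref{thm:B}}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
  Let $c_0,b_0$ be as in Theorem~\ref{thm:C}. Choose $\eta>0$ so small that
  $b_1=b_0/(1+\eta)^2>1$, and let $N$ be given by Proposition~\ref{pro:torus}. By
  Remark~\ref{rem:factor},
  \begin{equation}\label{eq:final}
    \lust(H^p(\T^n))\ge(1+\eta)^{-2l}\lust(X_l^p)\ge c_0b_1^l,\qquad 4Nl\le n\le\infty.
  \end{equation}
  In the same way, Proposition~\ref{pro:radial} gives $\lust(P^p(m))\ge c_0b_0^l\ge c_0b_1^l$ for
  $n\ge4l$. If $4N\le n<\infty$, we take $l=\lfloor n/(4N)\rfloor$ in both estimates. If $n<4N$, we use
  the trivial bound $\lust(E)\ge1$. The assertion follows with $b=b_1^{1/(4N)}$ and
  $c=\min(c_0,1)/b_1$.
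\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
  For $n=\infty$, inequality~\eqref{eq:final} holds for every $l\in\N$. Hence
  \begin{equation*}
    \lust(\HH^p)=\lust(H^p(\T^\infty))=\infty.
  \end{equation*}
  Assertions~(i) and~(ii) follow from the facts recalled after Definition~\ref{dfn:lust}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AA} A.~Acuaviva and P.~Acuaviva, \emph{Mathematical discovery in the wild: AI-guided proofs
  in Banach space theory}, arXiv:2607.17388.

\bibitem{AOS} A.~Aleman, J.-F.~Olsen and E.~Saksman, \emph{Fourier multipliers for Hardy spaces of
  Dirichlet series}, Int. Math. Res. Not. IMRN (2014), 4368--4378.

\bibitem{Bayart} F.~Bayart, \emph{Hardy spaces of Dirichlet series and their composition operators},
  Monatsh. Math. \textbf{136} (2002), 203--236.

\bibitem{Beckner} W.~Beckner, \emph{Inequalities in Fourier analysis}, Ann. of Math. (2) \textbf{102}
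  (1975), 159--182.

\bibitem{Boas} R.~P.~Boas, \emph{Isomorphism between $H^p$ and $L^p$}, Amer. J. Math. \textbf{77}
  (1955), 655--656.

\bibitem{Bohr} H.~Bohr, \emph{\"Uber die Bedeutung der Potenzreihen unendlich vieler Variabeln in der
  Theorie der Dirichletschen Reihen $\sum a_n/n^s$}, Nachr. Ges. Wiss. G\"ottingen Math.-Phys. Kl.
  (1913), 441--488.

\bibitem{DGMS} A.~Defant, D.~Garc\'ia, M.~Maestre and P.~Sevilla-Peris, \emph{Dirichlet series and
  holomorphic functions in high dimensions}, Cambridge University Press, 2019.

\bibitem{DJT} J.~Diestel, H.~Jarchow and A.~Tonge, \emph{Absolutely summing operators}, Cambridge
  University Press, 1995.

\bibitem{Ebenstein} S.~E.~Ebenstein, \emph{Some $H^p$ spaces which are uncomplemented in $L^p$},
  Pacific J. Math. \textbf{43} (1972), 327--339.

\bibitem{FJT} T.~Figiel, W.~B.~Johnson and L.~Tzafriri, \emph{On Banach lattices and spaces having
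  local unconditional structure, with applications to Lorentz function spaces}, J. Approx. Theory
  \textbf{13} (1975), 395--412.

\bibitem{GL} Y.~Gordon and D.~R.~Lewis, \emph{Absolutely summing operators and local unconditional
  structures}, Acta Math. \textbf{133} (1974), 27--48.

\bibitem{HLS} H.~Hedenmalm, P.~Lindqvist and K.~Seip, \emph{A Hilbert space of Dirichlet series and
  systems of dilated functions in $L^2(0,1)$}, Duke Math. J. \textbf{86} (1997), 1--37.

\bibitem{HV} B.~Hollenbeck and I.~E.~Verbitsky, \emph{Best constants for the Riesz projection},
  J. Funct. Anal. \textbf{175} (2000), 370--392.

\bibitem{Ketonen} T.~Ketonen, \emph{On unconditionality in $L_p$ spaces}, Ann. Acad. Sci. Fenn.
  Ser.~A~I Math. Dissertationes \textbf{35} (1981).

\bibitem{KT} R.~Komorowski and N.~Tomczak-Jaegermann, \emph{Banach spaces without local unconditional
  structure}, Israel J. Math. \textbf{89} (1995), 205--226.

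\bibitem{LMMS} R.~Lechner, P.~Motakis, P.~F.~X.~M\"uller and Th.~Schlumprecht, \emph{The space
  $L_1(L_p)$ is primary for $1<p<\infty$}, Forum Math. Sigma \textbf{10} (2022), e32.

\bibitem{LS} R.~Lechner and T.~Speckhofer, \emph{Factorization in Haar system Hardy spaces},
  arXiv:2310.10572.

\bibitem{Lieb} E.~H.~Lieb, \emph{Proof of an entropy conjecture of Wehrl}, Comm. Math. Phys.
  \textbf{62} (1978), 35--41.

\bibitem{Maurey} B.~Maurey, \emph{Isomorphismes entre espaces $H_1$}, Acta Math. \textbf{145} (1980),
  79--120.

\bibitem{Pisier} G.~Pisier, \emph{Some results on Banach spaces without local unconditional
  structure}, Compositio Math. \textbf{37} (1978), 3--19.

\bibitem{SS} E.~Saksman and K.~Seip, \emph{Some open questions in analysis for Dirichlet series},
  Contemp. Math. \textbf{679}, Amer. Math. Soc., 2016, 179--191.

\bibitem{ST} G.~Samorodnitsky and M.~S.~Taqqu, \emph{Stable non-Gaussian random processes}, Chapman \&
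  Hall, 1994.

\end{thebibliography}

\end{document}
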